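\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem{Rem}[Def]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\cQ}{\mathsf{Q}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\hH}{\widehat{H}}
\newcommand{\hV}{\widehat{V}}
\newcommand{\yy}{\mathbf{y}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\modfd}{\text{-}\mathrm{mod}_{\mathrm{fd}}}
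\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator*{\Res}{Res}

\title{Acyclic quiver type quantum affine Schur-Weyl duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $Q$ be an arbitrary finite acyclic quiver and $\g$ its Kac-Moody algebra.
We construct a bimodule over the quantum loop algebra of $\g$ and the quiver
Hecke algebra of $Q$. The induced functor embeds the whole category of
finite-dimensional modules over the completed quiver Hecke algebra into the
category of integrable modules. It is exact and fully faithful, it preserves
simplicity, and it turns convolution products into products of $q$-characters.
In particular, every element of the dual canonical basis is realized by a simple
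integrable module. This carries the Dynkin quiver type duality of
Hernandez-Leclerc, Kang-Kashiwara-Kim and Fujita over to quantum toroidal
algebras and to wild types.
\end{abstract}

\section{Introduction}

The classical Schur-Weyl duality compares the representations of
$\mathfrak{sl}_{n+1}$ with those of symmetric groups by means of a bimodule.
Its quantum affine version \cite{CP96, GRV94} does the same for the quantum loop
algebra $U_q(L\mathfrak{sl}_{n+1})$ and affine Hecke algebras.

There is also a version for each Dynkin quiver $Q$.
Let $\g$ be the corresponding Lie algebra and $N$ its maximal unipotent group.
Hernandez-Leclerc \cite{HL15} found a category
$\Cc_Q=\bigoplus_\beta \Cc_{Q,\beta}$ of finite-dimensional $U_q(L\g)$-modules
whose simple objects give the dual canonical basis of $\C[N]$.
The same basis comes from the simple modules over the completed quiver Hecke
algebras $\hH_Q(\beta)$. Kang-Kashiwara-Kim \cite{KKK15} explained this
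coincidence by a bimodule $\hV^{\otimes\beta}$ built from $R$-matrices.
Fujita \cite{Fujita17, Fujita18} realized the bimodule geometrically and proved
that it gives an equivalence
$$
\hH_Q(\beta)\modfd \xrightarrow{\ \simeq\ } \Cc_{Q,\beta};\qquad
M\mapsto \hV^{\otimes\beta}\otimes_{\hH_Q(\beta)}M.
$$
Naoi \cite{Naoi21} proved the corresponding statement for the other quantum
affine algebras.

Both algebras are defined for any acyclic quiver $Q$. Then $\g$ is a symmetric
Kac-Moody algebra, and $U_q(L\g)$ is a quantum toroidal algebra when $Q$ is affine.
However, the constructions above depend on the Dynkin hypothesis. They attach a
fundamental module to each simple root through the Auslander-Reiten quiver of the
derived category of $Q$, which is connected only in the Dynkin case.
In general, graded quiver varieties describe the integrable modules in the
category $\mathcal{O}$ \cite{Nakajima01, Hernandez05}, and they have been related to
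finite-dimensional unipotent subgroups of $N$ \cite{Nakajima11, KQ14}.
Two other kinds of results are known beyond finite type.
Varagnolo-Vasserot \cite{VV96} related quantum toroidal algebras of type
$\mathsf{A}$ to double affine Hecke algebras. Quiver Hecke algebras and their
variants describe weight modules over truncated \emph{shifted} algebras
\cite{KTWWY, VV25}, and these modules are not integrable in general.

In this paper we remove the Dynkin hypothesis. We keep the unshifted algebra
and the integrability, and we leave the category $\mathcal{O}$.
The presentation of $U_q(L\g)$ and the fundamental $\ell$-weights $Y_{i,r}$ are
recalled in Subsection~\ref{Ssec:loop}. We write $\circ$ for the convolution
product and $L(i)$ for the simple $\hH_Q(\alpha_i)$-module.

\begin{Thm}[=Theorem~\ref{Thm:main}]\label{Thm:intro}
Let $Q$ be a finite acyclic quiver, and assume that $q\in\C^\times$ is not a root of unity.
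There are $(U_q(L\g),\hH_Q(\beta))$-bimodules $\hV^{\otimes\beta}$, one for each sum
$\beta$ of simple roots, such that the functor
$$
\cF:\bigoplus_\beta \hH_Q(\beta)\modfd\to U_q(L\g)\text{-}\mathrm{mod};\qquad
M\mapsto \hV^{\otimes\beta}\otimes_{\hH_Q(\beta)}M
$$
has the following properties.
\begin{enumerate}
\item It is exact and fully faithful. Each $\cF(M)$ is integrable and has
finite-dimensional $\ell$-weight spaces.
\item It induces a bijection between the submodules of $M$ and those of $\cF(M)$.
In particular, it sends simple modules to simple modules.
\item We have $\chi_q(\cF(M\circ M'))=\chi_q(\cF(M))\,\chi_q(\cF(M'))$.
\item If $i$ is a source (resp.~a sink), then $\cF(L(i))$ is the simple module of
highest $\ell$-weight $Y_{i,0}$ (resp.~of lowest $\ell$-weight $Y_{i,1}^{-1}$).
\end{enumerate}
\end{Thm}

The $q$-character of $\cF(M)$ is determined by the character of $M$ through the
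explicit formula (\ref{Eq:dim}). We obtain a Kac-Moody version of the theorem of
Hernandez-Leclerc, in which $N$ is the full pro-unipotent group.

\begin{Thm}[=Corollary~\ref{Cor:basis}]
The assignment $M\mapsto\chi_q(\cF(M))$ defines an injective ring homomorphism on
$\C[N]$. It sends the elements of the dual canonical basis to the $q$-characters of
pairwise non-isomorphic simple integrable $U_q(L\g)$-modules.
\end{Thm}

Suppose for example that $Q$ is connected and not Dynkin, and that every vertex is a source or a
sink. Take any product of the $q$-characters of the infinite-dimensional highest and
lowest weight modules in Theorem~\ref{Thm:intro}~(4). It is a \emph{finite} sum of simple $q$-characters,
with multiplicities given by the dual canonical basis. Some particular integrable modules arising
from such products were studied by Mansuy \cite{Mansuy} in toroidal type $\mathsf{A}$.

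The proof uses neither $R$-matrices nor quiver varieties. We enlarge $Q$ so that a long
periodic word in its vertices becomes part of a reduced word, and we transport $M$
along half of this word by Kato's reflection functors \cite{Kato20}.
The $\ell$-weight spaces then appear as multiplicity spaces of an extremal object in a
cyclotomic quotient. The Drinfeld generators move one strand between two
consecutive occurrences of a letter. Finally we let the length of the word tend to infinity.

Several ingredients have precedents. Our operators are local forms of the
difference operators of \cite{GKLO, FT19}, whose relation to quiver Hecke algebras goes back to
\cite{KTWWY}. Lemma~\ref{Lem:moves} is close to Weekes' generation theorem for
Coulomb branches \cite{Weekes}. On characters, pairing with an extremal object is
the twist map of \cite{BFZ}, which was categorified by a different method in \cite{KKOP21}.

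We do not prove that the image of $\cF$ is closed under extensions outside
Dynkin type, and (3) concerns only $q$-characters. The limit is taken by a compactness argument, so we do not
single out a preferred bimodule.

Section~\ref{Sec:pre} introduces the two algebras and states the results that we quote.
In Section~\ref{Sec:ext}, we construct finite approximations of the functor and compute
their dimensions. In Section~\ref{Sec:SW}, we define the action of $U_q(L\g)$ and pass to the limit.

\paragraph{Convention.}
We work over $\C$. For an algebra $A$, the category of finite-dimensional left
modules is $A\modfd$. We call a functor between abelian categories a \emph{closed embedding} if it is
exact and fully faithful and its essential image is closed under subquotients.

\section{Quantum loop algebras and quiver Hecke algebras}\label{Sec:pre}

\subsection{Notation}

Let $J$ be the vertex set of a finite quiver without loops. We write $h_{ij}$ for the number of
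arrows $i\to j$ and put $b_{ij}=h_{ij}+h_{ji}$. The Kac-Moody algebra with Cartan matrix
$(2\delta_{ij}-b_{ij})$ has Chevalley generators $E_j,F_j$, simple roots $\alpha_j$,
simple coroots $h_j$ and simple reflections $r_j$. The $E_j$ generate $\n^+$ and the $F_j$
generate $\n^-$. We put $U^\pm=U(\n^\pm)$ and $\cQ^+=\sum_j\Z_{\ge0}\alpha_j$.
For $w$ in the Weyl group, $\bar w$ denotes its usual lift, which acts on integrable modules.

We fix an acyclic quiver $Q$ with vertex set $I=\{1,\dots,n\}$, numbered so that
$i\to j$ implies $i>j$. Its Kac-Moody algebra is $\g$. We also fix $q=e^{\hbar}\in\C^\times$
which is not a root of unity.

\subsection{Quantum loop algebra}\label{Ssec:loop}

Put $d_{ij}=q^{-1}$ for $i<j$ and $d_{ij}=q$ for $i>j$, and set
$$
g_{ii}(u)=\frac{q^2u-1}{u-q^2},\qquad
g_{ij}(u)=\left(\frac{q^{-1}d_{ij}u-1}{d_{ij}u-q^{-1}}\right)^{b_{ij}}\quad(i\ne j).
$$
Then $g_{ij}(u)g_{ji}(u^{-1})=1$. The algebra $U_q(L\g)$ is generated by the coefficients of
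$x_i^\pm(z)=\sum_{m\in\Z}x^\pm_{i,m}z^{-m}$ and
$\psi^\pm_i(z)=\sum_{\pm m\ge0}\psi^\pm_{i,m}z^{-m}$ for $i\in I$, with the following relations.
\begin{itemize}
\item[(R1)] The $\psi^\pm_{i,m}$ commute, and $\psi^+_{i,0}\psi^-_{i,0}=1$.
\item[(R2)] $\psi^\epsilon_i(z)x^\pm_j(w)=g_{ij}(z/w)^{\pm1}x^\pm_j(w)\psi^\epsilon_i(z)$,
expanded in $z^{-\epsilon}$ for $\epsilon=\pm1$.
\item[(R3)] $x^\pm_i(z)x^\pm_j(w)=g_{ij}(z/w)^{\pm1}x^\pm_j(w)x^\pm_i(z)$, after clearing the denominator.
\item[(R4)] $[x^+_{i,m},x^-_{j,l}]=\delta_{ij}(\psi^+_{i,m+l}-\psi^-_{i,m+l})/(q-q^{-1})$.
\item[(R5)] If $b_{ij}=1$, the symmetrization in $m,m'$ of
$$x^\pm_{i,m}x^\pm_{i,m'}x^\pm_{j,l}-(q+q^{-1})x^\pm_{i,m}x^\pm_{j,l}x^\pm_{i,m'}
+x^\pm_{j,l}x^\pm_{i,m}x^\pm_{i,m'}$$ is zero.
\end{itemize}
By (R2), the commutator of $\psi^{\mp}_{i,0}\psi^\pm_{i,\pm1}$ with $x^\epsilon_{i,m}$
is a non-zero multiple of $x^\epsilon_{i,m\pm1}$. With (R4), this shows that the finite set
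$\mathsf{G}=\{x^\pm_{i,0},\psi^\pm_{i,0},\psi^\pm_{i,\pm1}\}_{i\in I}$ generates the algebra.

\begin{Rem}\label{Rem:height}
Suppose that $Q$ has a height function $\xi$, so that $\xi_i=\xi_j+1$ if $i\to j$.
This holds for every tree, and whenever all vertices are sources or sinks.
Replacing $z$ by $q^{-\xi_i}z$ in the $i$-th currents removes the factors $d_{ij}$.
If moreover $Q$ has no multiple arrows, we get the usual quantum affinization
\cite{Nakajima01, Hernandez05}. Our functions $g_{ij}$ give all parallel arrows the same weight, as in
\cite{Nakajima11, KQ14}, and we impose no Serre relation when $b_{ij}\ge2$.
\end{Rem}

A module is \emph{integrable} if, for each $i$, every vector lies in a finite-dimensional
subspace stable under all $x^\pm_{i,m}$ and $\psi^\pm_{i,m}$. The next lemma is well known
(cf.~\cite{GTL}).

\begin{Lem}\label{Lem:Serre}
Integrable operators which satisfy (R1)--(R4) also satisfy (R5).
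\end{Lem}
\begin{proof}
Let $\Sigma(m,m',l)$ be the operator in (R5), say with the sign $+$.
The space is a direct sum of finite-dimensional simple modules over the algebra
$U_q(\mathfrak{sl}_2)$ generated by $x^\pm_{i,0}$ and $\psi^\pm_{i,0}$.
The operator $\Sigma(0,0,0)$ commutes with $x^-_{i,0}$ and raises weights by $3$.
So it sends a highest vector of weight $c$ to a vector of weight $c+3$ which is killed by
$(x^-_{i,0})^{c+1}$. Such a vector is zero, and hence $\Sigma(0,0,0)=0$.

For $m\neq0$ we have $(q^m+q^{-m})^2\ne1$. By (R2), there is therefore a linear combination of the $m$-th
logarithmic coefficients of $\psi_i$ and $\psi_j$ whose commutator shifts the modes of $x_i^+$ by $m$
and kills $x_j^+$. The same is true with $i$ and $j$ exchanged. These commutators give
$\Sigma(0,0,l)=0$, then $\Sigma(m,0,l)=0$, and then $\Sigma(m,m',l)=0$.
\end{proof}

An \emph{$\ell$-weight space} is a simultaneous generalized eigenspace of the $\psi^\pm_i(z)$.
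For $(i,r)\in I\times\Z$, let $Y_{i,r}$ be the tuple of rational functions with $i$-th entry
$q(z-q^{2r-2})/(z-q^{2r})$ and all other entries $1$. We put
$$
A_{i,r}:=\bigl(g_{ji}(q^{-2r}z)\bigr)_{j\in I}
=Y_{i,r}Y_{i,r+1}\prod_{j>i}Y_{j,r}^{-b_{ij}}\prod_{j<i}Y_{j,r+1}^{-b_{ij}}.
$$
By unitriangularity, the $A_{i,r}$ and the $Y_{i,0}$ together form a basis of the group of Laurent
monomials in the $Y_{i,r}$. The \emph{$q$-character} $\chi_q$ is the formal sum of the
$\ell$-weights, counted with multiplicity.

For $\beta=\sum_{i\in I}\beta_i\alpha_i\in\cQ^+$ and a finitely supported
$v=(v_{i,r})\in\Z^{I\times\Z}$, we put
\begin{equation}\label{Eq:monomial}
\mathbf{m}(\beta,v):=\prod_iY_{i,0}^{\beta_i-\sum_{j<i}b_{ij}\beta_j}\prod_{i,r}A_{i,r}^{-v_{i,r}}.
\end{equation}
This monomial determines both $\beta$ and $v$. We write $\bar v_{i,0}=\beta_i-v_{i,0}$, and
$\bar v_{i,r}=-v_{i,r}$ for $r<0$. Let $\cP_\beta$ be the set of all $v$ such that
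$v_{i,0},\bar v_{i,0}\ge0$ and
\begin{equation}\label{Eq:P}
\begin{aligned}
0\le v_{i,r}&\le\textstyle\sum_{j<i}b_{ij}v_{j,r}+\sum_{j>i}b_{ij}v_{j,r-1}&&(r>0),\\
0\le \bar v_{i,r}&\le\textstyle\sum_{j<i}b_{ij}\bar v_{j,r+1}+\sum_{j>i}b_{ij}\bar v_{j,r}&&(r<0).
\end{aligned}
\end{equation}
These inequalities have the following consequence:
\begin{equation}\label{Eq:finite}
\text{only finitely many $v\in\cP_\beta$ have prescribed values outside $\{i\}\times\Z$.}
\end{equation}
Let $\mathbf{e}_{i,r}$ be the unit vectors. The \emph{neighbors} of $v$ are the elements
$v\pm\mathbf{e}_{i,r}$ which lie in $\cP_\beta$. By (\ref{Eq:finite}), they are finite in number.

\subsection{Quiver Hecke algebra}

We return to a quiver with vertex set $J$. For $\gamma\in\cQ^+$, let $H(\gamma)$ be its quiver Hecke algebra
\cite{KL09, Rouquier08} for the polynomials $(-1)^{h_{ij}}(u-u')^{b_{ij}}$, and let
$\hH(\gamma)$ be the completion along the grading. We add the subscript $Q$ when the quiver is $Q$.
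The character of $M\in\hH(\gamma)\modfd$ is the linear form on $U^-$ given by
$$\ch_M(F_{j_d}\cdots F_{j_1})=\dim e(j_1,\dots,j_d)M.$$
Characters identify the complexified Grothendieck ring with the graded dual $\C[N]$ of $U^-$.
The simple modules give the dual canonical basis \cite{VV11, Rouquier12}.

For a dominant weight $\Lambda$, let $V(\Lambda)$ be the simple highest weight module, with its contravariant form
$(\,,\,)$. Let $\cL_{\Lambda-\gamma}$ be the category of finite-dimensional modules over the cyclotomic quotient of
$H(\gamma)$ defined by $\Lambda$, and put $\cL=\bigoplus_\gamma\cL_{\Lambda-\gamma}$.
Let $\eta_0$ be the simple object of $\cL_\Lambda$.

\begin{Thm}[\cite{KK12, Webster17}; see also \cite{Brundan16}]\label{Thm:cyc}
The Kac-Moody $2$-category $\cU$ acts on $\cL$. In particular, there are exact biadjoint functors
$E_j,F_j$, and $H(\gamma)$ acts on the sum $F^\gamma$ of all products of the $F_j$ of degree $\gamma$.
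The complexified Grothendieck group of $\cL$ is $V(\Lambda)$, and
$\dim\Hom(P,X)=([P],[X])$ if $P$ is projective. Thus $([X],u[\eta_0])=\ch_X(u)$ for $u\in U^-$.
\end{Thm}

We use two further standard facts. First, the $2$-morphisms of $\cU$ between two products of the
$E_j$ are spanned by elements of $H(\gamma)$ multiplied by endomorphisms of the identity
$1$-morphism of the source weight \cite[Section 3.2]{KL10}. Second, by \cite{CR08}:
\begin{equation}\label{Eq:sl2}
\parbox{0.82\textwidth}{if $c=\mu(h_j)\ge0$, then $F_j^{(c)}$ and $E_j^{(c)}$ are mutually inverse equivalences between
$\{X\in\cL_\mu\mid E_jX=0\}$ and $\{X\in\cL_{r_j\mu}\mid F_jX=0\}$.}
\end{equation}
On classes, these equivalences act by $\pm\bar r_j$.

\begin{Thm}[Kato \cite{Kato20}; see also \cite{KKOP25, Murata25}]\label{Thm:Kato}
For $j\in J$, there is an equivalence $\T_j$ from the Serre subcategory of modules $M$ with $\ch_M(U^-F_j)=0$
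to the Serre subcategory of modules $M$ with $\ch_M(F_jU^-)=0$. It sends degree $\gamma$ to degree $r_j\gamma$ and
commutes with convolution. Moreover
$$\ch_{\T_jM}\circ\Ad(\bar r_j)=\pm\ch_M\quad\text{on }U(\n^-\cap r_j\n^-).$$
\end{Thm}

The equivalence comes from a Morita equivalence of graded algebras, so it applies to our ungraded
modules. The last formula is the classical limit of the fact that $\T_j$ induces Lusztig's symmetry,
which preserves the bilinear form \cite[38.2.1]{Lusztig93}.

\section{Extremal objects and divided powers}\label{Sec:ext}

Fix a reduced word $(j_1,\dots,j_\ell)$ in $J$. We call its indices \emph{slots}. For
$a\in\Z_{\ge0}^\ell$, put
$$F^{(a)}=F_{j_\ell}^{(a_\ell)}\cdots F_{j_1}^{(a_1)},\qquad
E^{(a)}=E_{j_1}^{(a_1)}\cdots E_{j_\ell}^{(a_\ell)}.$$

\subsection{Extremal objects}

Put $\lambda_s=r_{j_s}\cdots r_{j_1}\Lambda$ and $c_s=\lambda_{s-1}(h_{j_s})$, and define
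$\eta_s=F_{j_s}^{(c_s)}\eta_{s-1}$. By (\ref{Eq:sl2}), the category $\cL_{\lambda_s}$ is
semisimple and $\eta_s$ is its only simple object.

\begin{Prop}\label{Prop:full}
Let $\iota:\mathcal{M}\to\cL_{\lambda_\ell+\gamma}$ be a closed embedding. Then every natural
endomorphism of the functor $\Hom(\eta_\ell,F^\gamma\iota(-))$ is induced by an element of $H(\gamma)$.
\end{Prop}
\begin{proof}
We first show by induction on $s$ that $\Hom_\cU(Z,Z')\to\Hom(Z\eta_s,Z'\eta_s)$ is surjective for all
$1$-morphisms $Z,Z'$ of the idempotent completion of $\cU$. By adjunction, it suffices to treat $Z=1$.

The commutation isomorphisms in $\cU$ make $Z'$ a summand of a sum of products in which all the $E_j$ act first.
Such a product of degree zero either kills $\eta_0$ or is the identity. This settles $s=0$.
For $s>0$, put $G=F_{j_s}^{(c_s)}E_{j_s}^{(c_s)}$. Since $E_{j_s}^{(c_s)}\eta_s\cong\eta_{s-1}$, the
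induction hypothesis shows that every morphism $G\eta_s\to Z'G\eta_s$ comes from $\cU$.
The unit $\eta_s\to G\eta_s$ and the counit $G\eta_s\to\eta_s$ also come from $\cU$.
They are non-zero maps between simple objects, so they are isomorphisms. This completes the induction.

Let $P=E^\gamma\eta_\ell$, where $E^\gamma$ is adjoint to $F^\gamma$. Our functor is $\Hom(P,\iota(-))$, and $P$ is projective.
Endomorphisms of the identity act on $\eta_\ell$ by scalars. Hence every element of $\End(P)$ comes from $H(\gamma)$.
The image of $\iota$ consists of the modules killed by some ideal $\mathfrak{a}$ of the cyclotomic quotient.
On this image the functor is represented by $P/\mathfrak{a}P$, and $\End(P)\to\End(P/\mathfrak{a}P)$ is surjective.
\end{proof}

The next lemma holds for an arbitrary word, and we shall apply it to segments of our word.

\begin{Lem}\label{Lem:classical}
Let $\xi_0,\dots,\xi_\ell\in V(\Lambda)$ be weight vectors such that $E_{j_s}\xi_{s-1}=0$ and
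$\xi_s=\pm\bar r_{j_s}\xi_{s-1}$ for all $s$.
\begin{enumerate}
\item We have $F_{j_s}^{(a_s)}\cdots F_{j_1}^{(a_1)}\xi_0\in U^+\xi_s$ and
$E_{j_{s+1}}^{(a_{s+1})}\cdots E_{j_\ell}^{(a_\ell)}\xi_\ell\in U^-\xi_s$.
\item Each $F^{(a)}\xi_0$ is a linear combination of the vectors $E^{(a')}\xi_\ell$.
\end{enumerate}
\end{Lem}
\begin{proof}
The space $U^+\xi_s$ contains $\xi_{s-1}$, and it is stable under $F_{j_s}$ because $F_{j_s}\xi_s=0$.
This gives the first part of (1) by induction. The second part is symmetric.

For (2), put $\mathsf{x}_j(t)=\exp(tE_j)$ and $\mathsf{y}_j(t)=\exp(tF_j)$ with $t>0$.
The operators $\mathsf{x}_i(t')$ and $\mathsf{y}_j(t)$ commute for $i\neq j$, and
$$\mathsf{y}_j(t)\mathsf{x}_j(t')=\mathsf{x}_j\bigl(\tfrac{t'}{1+tt'}\bigr)(1+tt')^{-h_j}\,\mathsf{y}_j\bigl(\tfrac{t}{1+tt'}\bigr).$$
Also, $\mathsf{y}_{j_s}(t)\xi_{s-1}$ is a multiple of $\mathsf{x}_{j_s}(t^{-1})\xi_s$. By induction on $s$, the vector
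$\mathsf{y}_{j_s}(t_s)\cdots\mathsf{y}_{j_1}(t_1)\xi_0$ is a multiple of
$\mathsf{x}_{j_1}(t'_1)\cdots\mathsf{x}_{j_s}(t'_s)\xi_s$ for some positive $t'_1,\dots,t'_s$.
Since the positive tuples are Zariski dense, (2) follows.
\end{proof}

\subsection{Moving one strand}

For $a$ with $\sum_sa_s\alpha_{j_s}=\gamma$, let $\varepsilon_a\in H(\gamma)$ be the idempotent which defines $F^{(a)}$.
Put $\cS(a',a)=\varepsilon_{a'}H(\gamma)\varepsilon_a$. Attach to each slot $s$ an alphabet $\yy_s$ of $a_s$ variables,
and let $\Sym_a$ be the ring of polynomials symmetric in each alphabet. The faithful polynomial representation
\cite{KL09, Rouquier08} realizes $\cS(a',a)$ as a space of operators $\Sym_a\to\Sym_{a'}$.
We recall its standard spanning set (cf.~\cite[Section 3]{SW11}).

A \emph{pattern} from $a$ to $a'$ is a non-negative integer matrix $\dd=(\dd_{st})$ with row sums $a$ and column
sums $a'$, such that $\dd_{st}=0$ unless $j_s=j_t$. We think of it as $\dd_{st}$ strands with source $s$ and target $t$.
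Let $\rk_\dd(\sigma,\tau)$ be the number of strands with source $>\sigma$ and target $\le\tau$.
Patterns label parabolic double cosets, and the Bruhat order is the pointwise order on the functions $\rk_\dd$.
Each element of $\cS(a',a)$ can be written uniquely as
$$
f\longmapsto\sum_\dd\ \sum_{(\yy_{st})}C_\dd\cdot f\Bigl(\bigsqcup_t\yy_{1t},\dots,\bigsqcup_t\yy_{\ell t}\Bigr).
$$
The inner sum runs over the decompositions $\yy_t=\bigsqcup_s\yy_{st}$ of the target alphabets with
$|\yy_{st}|=\dd_{st}$. The coefficient $C_\dd$ is a rational function symmetric in each $\yy_{st}$.
Write $(\yy-\yy')$ for $\prod_{y\in\yy,\,y'\in\yy'}(y-y')$, and put
$$
\kappa_\dd=\prod_{s<s',\ t>t'}(\yy_{st}-\yy_{s't'})^{h_{j_sj_{s'}}}\Big/
\prod_{s<s',\ t\ge t',\ j_s=j_{s'}}(\yy_{st}-\yy_{s't'}).
$$
The basis theorem for $H(\gamma)$ shows that $\cS(a',a)$ is spanned by operators $\Theta(\dd,p)$ which split the slots,
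cross the strands in a minimal way, multiply by $p$, and merge.
Here $p$ is a polynomial symmetric in each $\yy_{st}$, and $\Theta(\dd,p)$ is linear in $p$.
It has $C_\dd=p\kappa_\dd$, and $C_{\dd'}=0$ unless $\dd'\le\dd$.
By triangularity, an operator which involves only patterns $<\dd$ is a sum of operators $\Theta(\dd',p')$ with $\dd'<\dd$.
We call such an operator \emph{lower than $\dd$}.

A \emph{position} is a pair $k=(s,t)$ of consecutive occurrences $s<t$ of one letter $i$.
Put $D_\sigma(z)=\prod_{y\in\yy_\sigma}(z-y)$. For $p\in\C[z]$, we have the following elements of $\cS$,
which move one strand across $k$ to the left and to the right:
\begin{align*}
L_k[p]f&=\sum_{y\in\yy_s}p(y)\,\frac{\prod_{s<\sigma<t}D_\sigma(y)^{h_{j_\sigma i}}}{D_s'(y)}\,
f(\yy_s\setminus y,\ \yy_t\cup y),\\
R_k[p]f&=\sum_{y\in\yy_t}p(y)\,\frac{\prod_{s<\sigma<t}D_\sigma(y)^{h_{ij_\sigma}}}{D_t'(y)}\,
f(\yy_s\cup y,\ \yy_t\setminus y).
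\end{align*}
In their anticommutator, the terms which move two different variables cancel. Hence
\begin{equation}\label{Eq:anti}
L_k[p]R_k[1]+R_k[1]L_k[p]=\sum_{y\in\yy_s\cup\yy_t}\Res_{z=y}\
p(z)\frac{\prod_{s<\sigma<t}D_\sigma(z)^{b_{ij_\sigma}}}{D_s(z)D_t(z)}.
\end{equation}

Let $\overleftarrow{\dd}_k$ be the number of strands of $\dd$ with letter $i$, source $\ge t$ and target $\le s$.
Let $\overrightarrow{\dd}_k$ be the number of those with source $\le s$ and target $\ge t$.

\begin{Lem}\label{Lem:moves}
Up to an operator lower than $\dd$, each $\Theta(\dd,p)$ is a sum of products
$p_0\,R\cdots R\,L\cdots L$ with $p_0\in\Sym_{a'}$. In each product, $L_k$ occurs $\overleftarrow{\dd}_k$ times
and $R_k$ occurs $\overrightarrow{\dd}_k$ times, for every $k$. The same is true with products $p_0\,L\cdots L\,R\cdots R$.
\end{Lem}
\begin{proof}
Suppose that some strand goes to the left. Choose such a strand whose target $\tau$ is as small as possible.
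Let $t$ be its source and let $k=(s,t)$ be the position ending at $t$.
Let $\dd'$ be the pattern obtained by changing the source of this strand to $s$.

Consider $\Theta(\dd'',p')L_k[p'']$ with $\dd''\le\dd'$. Its patterns arise from a pattern $\le\dd''$ by changing the
source of one strand from $s$ to $t$. Let $\tau_0$ be the target of that strand. We have $\tau_0\ge\tau$, because
$\tau\le s$ and $\rk_{\dd'}(\tau_0,\tau_0)=0$ for $\tau_0<\tau$. The change adds $1$ to $\rk(\sigma,\tau')$ exactly when
$s\le\sigma<t$ and $\tau'\ge\tau_0$. Thus only patterns $\le\dd$ occur, and $\dd$ occurs only for
$\dd''=\dd'$ and $\tau_0=\tau$.

By the choice of $\tau$, every strand with source $\ge s$ has target $\ge\tau$. Comparing $\kappa_\dd$ with
$\kappa_{\dd'}$, we find that the coefficient $C_\dd$ of $\Theta(\dd',p')L_k[p'']$ is
$$
\pm\,\kappa_\dd\sum_{y\in\yy_{t\tau}}\frac{p''(y)\,p'(\yy_{s\tau}\cup y,\ \yy_{t\tau}\setminus y,\dots)}
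{\prod_{y'\in\yy_{t\tau}\setminus y}(y-y')}.
$$
The numerators span all polynomials which are symmetric in $\yy_{t\tau}\setminus y$ and in each of the other alphabets.
The summation is linear over the symmetric polynomials and sends $y^{\dd_{t\tau}-1}$ to $1$.
Hence $\Theta(\dd,p)$ is a sum of operators $\Theta(\dd',p')L_k[p'']$, up to a lower one.

By symmetry, we can split off a factor $R_k$ whenever some strand goes to the right.
We have also seen that operators lower than $\dd'$ contribute operators lower than $\dd$.
The lemma follows by induction, if we exhaust one direction before the other.
\end{proof}

\subsection{Finite approximations}\label{Ssec:approx}

Fix $\beta=\sum_{i\in I}\beta_i\alpha_i\in\cQ^+$. For $N\ge1$, let $B_N$ be the quotient of $\hH_Q(\beta)$ by the $N$-th power of its radical.
It is finite-dimensional, and $\hH_Q(\beta)=\varprojlim B_N$.

For $\rho\ge1$, we enlarge $Q$ by new vertices $o_{i,r}$, where $i\in I$ and $-\rho\le r\le\rho+1$.
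Each new vertex is joined to every other vertex by two parallel arrows, whose direction is chosen independently of $\rho$.
Let $J_\rho$ be the new vertex set. From now on, our word is the concatenation of the blocks
$$(1,\ o_{1,r},\ 2,\ o_{2,r},\ \dots,\ n,\ o_{n,r}),\qquad r=-\rho,\dots,\rho+1.$$
No braid move applies to it, so it is reduced. For the same reason, an initial segment which ends with a new letter
stays reduced when we append any different letter.

We write $(i,r)$ for the slot of the letter $i$ in the block $r$.
For $|r|\le\rho$, the position formed by the slots $(i,r)$ and $(i,r+1)$ is denoted by $[i,r]$.
There are no other positions. Let $\ell_0$ be the last slot of the block $0$.

For $M\in B_N\modfd$ and $0\le s\le\ell_0$, put
\begin{gather*}
M_s=\T_{j_{s+1}}\cdots\T_{j_{\ell_0}}M,\qquad
\mu_s=\lambda_s-r_{j_{s+1}}\cdots r_{j_{\ell_0}}\beta,\\
a^\circ_s=\mu_{s-1}(h_{j_s})\quad(1\le s\le\ell_0),\qquad a^\circ_s=c_s\quad(s>\ell_0).
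\end{gather*}
We check below that $M_s$ is defined. We take $\Lambda$ so dominant that all $a^\circ_s$ are positive and
$M_0\in\cL$ for every $M$. It suffices to require the latter for $M=B_N$. Then we put
$$X_0=M_0,\qquad X_s=F_{j_s}^{(a_s^\circ)}X_{s-1}\in\cL_{\mu_s}\quad(1\le s\le\ell_0).$$

\begin{Prop}\label{Prop:transport}
The modules $M_s$ are defined, and the following statements hold.
\begin{enumerate}
\item We have $E_{j_s}X_{s-1}=0$. Each functor $M\mapsto X_s$ is a closed embedding.
\item Suppose that $j_s$ is a new letter. Then $([X_s],u[\eta_s])=\ch_{M_s}(u)$ for every polynomial $u$ in the $F_j$ with $j\ne j_s$.
\end{enumerate}
\end{Prop}
\begin{proof}
Put $\n_w=\n^-\cap w\n^+$. We prove by descending induction on $s$ that $M_s$ is defined and that, for $w=r_{j_{s+1}}\cdots r_{j_{\ell_0}}$,
\begin{equation}\label{Eq:invariance}
\ch_{M_s}(\n_wU^-)=0,\qquad \ch_{M_s}\circ\Ad(\bar w)=\pm\ch_M\ \text{ on }U(\n^-\cap w^{-1}\n^-).
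\end{equation}
Assume this for $s$, and put $j=j_s$. The positive root $w^{-1}\alpha_j$ involves the new letter $j_{\ell_0}$,
which does not occur in $\beta$. Since $U^-=\n_wU^-\oplus U(\n^-\cap w\n^-)$, we get $\ch_{M_s}(U^-F_j)=0$.
So $M_{s-1}$ is defined. The space $\Ad(\bar r_j)\n_w$ is an ideal of $\n_{r_jw}$ complementary to $\C F_j$. Therefore
$$\n_{r_jw}U^-=F_jU^-+(\Ad(\bar r_j)\n_w)\,U(\n^-\cap r_j\n^-),$$
and Theorem~\ref{Thm:Kato} gives (\ref{Eq:invariance}) for $s-1$.

Now put $w_s=r_{j_1}\cdots r_{j_s}$, and assume inductively that $[X_{s-1}]=\pm\bar w_{s-1}^{-1}[X_0]$.
The element $\Ad(\bar w_{s-1})F_{j_s}$ lies in $\n_{w_{\ell_0}}$. By (\ref{Eq:invariance}) for $M_0$,
the class $[X_{s-1}]$ is orthogonal to $F_{j_s}V(\Lambda)$. Hence $E_{j_s}X_{s-1}=0$, and (\ref{Eq:sl2}) completes the induction and the proof of (1).

In (2) we have $u\in U(\n^-\cap w_s^{-1}\n^-)$. So the left hand side equals
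$\pm\ch_{M_0}(\Ad(\bar w_s)u)=\pm\ch_{M_s}(u)$. Both sides of (2) are non-negative on monomials, so the sign is $+$.
\end{proof}

Let $v\in\Z^{I\times\Z}$ be supported in $|r|\le\rho$. Define $a=a(v)$ by
$$a_{(i,r)}=a^\circ_{(i,r)}+v_{i,r}-v_{i,r-1}-\delta_{r,0}\beta_i,$$
and by $a_s=a^\circ_s$ if $j_s$ is a new letter. In this way we get exactly the integer vectors $a$ with
$\sum_sa_s\alpha_{j_s}=\mu_0-\lambda_\ell$. We define an exact functor on $B_N\modfd$ by
$$V_v(M):=\Hom(\eta_\ell,\,F^{(a(v))}X_0),$$
which we take to be zero if $a(v)$ has a negative entry. By adjunction,
\begin{equation}\label{Eq:dim}
d_v(M):=\dim V_v(M)=\bigl([X_0],\,E^{(a(v))}[\eta_\ell]\bigr).
\end{equation}
The spaces $\cS(a',a)$ and their completions act on these functors. The operator $L_{[i,r]}$ maps $V_v$ to
$V_{v+\mathbf{e}_{i,r}}$, and $R_{[i,r]}$ maps $V_v$ to $V_{v-\mathbf{e}_{i,r}}$.

\begin{Prop}\label{Prop:dim}
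The numbers $d_v(M)$ have the following properties.
\begin{enumerate}
\item We have $d_v(M)=0$ unless $v\in\cP_\beta$.
\item The number $d_v(M)$ does not depend on $\Lambda$ or $\rho$.
\item We have $d_v(M\circ M')=\sum_{v'+v''=v}d_{v'}(M)\,d_{v''}(M')$.
\item There is a finite set $S_0\subset\cP_\beta$ of elements with $\bar v=0$ such that the $d_v$ with $v\in S_0$ span the dual
of the complexified Grothendieck group of $\hH_Q(\beta)\modfd$.
\end{enumerate}
\end{Prop}
\begin{proof}
(1) Put $\pi_s=\mu_0-\sum_{t\le s}a_t\alpha_{j_t}$. Then
\begin{align*}
\lambda_{\ell_0}-\pi_{\ell_0}&=\textstyle\sum_jv_{j,0}\alpha_j,\qquad
\pi_{\ell_0}-\mu_{\ell_0}=\sum_j\bar v_{j,0}\alpha_j,\\
\lambda_s-\pi_s&=\textstyle\sum_{j\le i}v_{j,r}\alpha_j+\sum_{j>i}v_{j,r-1}\alpha_j&&(s=(i,r),\ r>0),\\
\pi_{s-1}-\mu_{s-1}&=\textstyle\sum_{j<i}\bar v_{j,r+1}\alpha_j+\sum_{j\ge i}\bar v_{j,r}\alpha_j&&(s=(i,r+1),\ r<0).
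\end{align*}
Assume $d_v(M)\ne0$. By Lemma~\ref{Lem:classical}~(1), $\pi_s$ is a weight of $U^-[\eta_s]$ for $s\ge\ell_0$,
and a weight of $U^+[X_s]$ for $s\le\ell_0$. So all these differences lie in $\cQ^+$.
In the second line we have $F_i[\eta_s]=0$, whence $U^-[\eta_s]=U(\n^-\cap r_i\n^-)[\eta_s]$.
Thus $r_i(\lambda_s-\pi_s)\in\cQ^+$, which is the upper bound for $v_{i,r}$ in (\ref{Eq:P}).
In the third line, $E_i[X_{s-1}]=0$ gives the upper bound for $\bar v_{i,r}$ in the same way.

(2) and (3). The generating function of (\ref{Eq:dim}) is
$$\sum_vd_v(M)\,t^{a(v)}=\bigl([X_0],\ \exp(t_1E_{j_1})\cdots\exp(t_\ell E_{j_\ell})[\eta_\ell]\bigr).$$
Use the weights $\Lambda$, $\Lambda'$ and $\Lambda+\Lambda'$ for $M$, $M'$ and $M\circ M'$ respectively.
The embedding $V(\Lambda+\Lambda')\subset V(\Lambda)\otimes V(\Lambda')$ sends extremal vectors to products of extremal vectors,
and $\ch_{(M\circ M')_0}=\ch_{M_0}\ch_{M'_0}$. So the generating functions multiply.
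Since $a(v)$ is additive in $(\Lambda,\beta,v)$, we obtain (3) for these weights.
For the unit module $M'$ we have $\cP_0=\{0\}$ and $d_0(M')=1$. This shows that $d_v(M)$ is independent of $\Lambda$.

Next, let $v$ be supported in $|r|\le\rho$, and compute $d_v(M)$ with $\rho+1$. We have $a=a^\circ$ on the first and the last block. Hence
$$d_v(M)=\bigl([X_{2n}],\ E_{j_{2n+1}}^{(a_{2n+1})}\cdots E_{j_{\ell-2n}}^{(a_{\ell-2n})}[\eta_{\ell-2n}]\bigr).$$
The vector $[\eta_{2n}]$ is a highest weight vector for the Kac-Moody algebra of $J_\rho$, and its weight is as dominant as we wish when $\Lambda$ is large.
By Proposition~\ref{Prop:transport}~(2), the right hand side is (\ref{Eq:dim}) for $\rho$ and this highest weight.

(4) Take $\rho\ge\sum_i\beta_i$, and let $S_0$ consist of the $v\in\cP_\beta$ which are supported in $|r|\le\rho$ and have $\bar v=0$.
This set is finite by (\ref{Eq:P}). The condition $\bar v=0$ means that $a_s=a^\circ_s$ for $s\le\ell_0$. In that case
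$$d_v(M)=\bigl([X_{\ell_0}],\ E_{j_{\ell_0+1}}^{(a_{\ell_0+1})}\cdots E_{j_\ell}^{(a_\ell)}[\eta_\ell]\bigr).$$
Every word of degree $\beta$ is a subword of $(j_{\ell_0+1},\dots,j_\ell)$. By Lemma~\ref{Lem:classical}~(2) and
Proposition~\ref{Prop:transport}~(2), each function $M\mapsto\ch_M(u)$ is therefore a linear combination of these $d_v$.
\end{proof}

\section{Acyclic quiver type quantum affine Schur-Weyl duality}\label{Sec:SW}

\subsection{The left action of $U_q(L\g)$}

We keep the notation of Subsection~\ref{Ssec:approx}. Put $\sh\zeta=e^{\zeta/2}-e^{-\zeta/2}$ and
$\widetilde D_\sigma(\zeta)=\prod_{y\in\yy_\sigma}\sh(\zeta-y)$. For a position $k=[i,r]=(s,t)$, we set
$$
K_k^+=\frac{\prod_{s<\sigma<t}\widetilde D_\sigma^{\,h_{ij_\sigma}}}{\widetilde D_t},\qquad
K_k^-=\frac{\prod_{s<\sigma<t}\widetilde D_\sigma^{\,h_{j_\sigma i}}}{\widetilde D_s},\qquad
K_i^\pm(\zeta)=\prod_{|r|\le\rho}K^\pm_{[i,r]}(\zeta-2r\hbar).
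$$
We define $\psi_i(e^\zeta)=K_i^+(\zeta)K_i^-(\zeta)$ and
\begin{align*}
x^+_{k,m}f&=\sum_{y\in\yy_t}\ \Res_{\zeta=y+2r\hbar}\bigl(e^{m\zeta}K_i^+(\zeta)\bigr)\,f(\yy_s\cup y,\ \yy_t\setminus y),\\
x^-_{k,m}f&=\frac{-1}{(q-q^{-1})^2}\sum_{y\in\yy_s}\ \Res_{\zeta=y+2r\hbar}\bigl(e^{m\zeta}K_i^-(\zeta)\bigr)\,f(\yy_s\setminus y,\ \yy_t\cup y).
\end{align*}
Because $q$ is not a root of unity, we can write
\begin{equation}\label{Eq:unit}
x^+_{k,m}=q^{2rm}R_k[e^{mz}u^+_k(z)],\qquad x^-_{k,m}=q^{2rm}L_k[e^{mz}u^-_k(z)].
\end{equation}
Here $u_k^\pm$ is an invertible power series in $z$ whose coefficients lie in the completion of the target ring $\Sym_{a'}$.
So these operators lie in the completion of $\cS$ and act on the $V_v$. We put $x^\pm_{i,m}=\sum_{|r|<\rho}x^\pm_{[i,r],m}$.

\begin{Prop}\label{Prop:rel}
Let $S\subset\cP_\beta$ be finite, and let $\rho$ be sufficiently large in terms of $S$. For $v\in S$, the function $\psi_i(z)$ is rational in $z$
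and regular at $\infty$ and $0$. Let $\psi_i^+(z)$ and $\psi_i^-(z)$ be its expansions at these points.
Then (R1)--(R4) hold on $V_v$, and the only eigenvalue of $(\psi_i(z))_{i\in I}$ on $V_v$ is $\mathbf{m}(\beta,v)$.
\end{Prop}
\begin{proof}
Choose $\rho$ so that the elements of $S$, their neighbors, and the neighbors of these are supported in $|r|<\rho$.
Put $\nu_s=\pi_{s-1}(h_{j_s})-a_s$, with $\pi_s$ as in the proof of Proposition~\ref{Prop:dim}.
For $k=(s,t)$, the total exponent of the factors $\sh$ in $K_k^+K_k^-$ is
$$\textstyle\sum_{s<\sigma<t}b_{ij_\sigma}a_\sigma-a_s-a_t=\nu_t-\nu_s.$$
We have $\nu_s=0$ on the first and the last block. So the total exponent in $\psi_i$ is zero.
Hence $\psi_i$ is rational in $z$ and satisfies $\psi_i(\infty)\psi_i(0)=1$, which gives (R1).
Symmetric polynomials of positive degree act nilpotently. The eigenvalue is therefore $\prod_{i,r}Y_{i,r}^{\nu_{(i,r)}}$,
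and the formulas for $\pi_s$ identify this with (\ref{Eq:monomial}).

Let $|r|<\rho$, and move a variable $y$ from the slot $(j,r)$ to the slot $(j,r+1)$. Put $\omega=y+2r\hbar$.
This multiplies $K_i^\pm(\zeta)$ by $\gamma^\pm_{ij}(\zeta-\omega)$, where
$$\gamma^+_{ii}(\zeta)=\frac{\sh(\zeta+2\hbar)}{\sh\zeta},\qquad\gamma^-_{ii}(\zeta)=\frac{\sh\zeta}{\sh(\zeta-2\hbar)}.$$
For $i>j$ we have $\gamma^+_{ij}(\zeta)=g_{ij}(e^\zeta)$ and $\gamma^-_{ij}=1$. For $i<j$ the roles of the two signs are exchanged. In all cases
\begin{equation}\label{Eq:gamma}
\gamma^+_{ij}(\zeta)\gamma^-_{ij}(\zeta)=g_{ij}(e^\zeta),\qquad\gamma^+_{ij}(\zeta)\gamma^-_{ji}(-\zeta)=1.
\end{equation}
The first identity gives (R2).

In a product of two operators, consider first a term which moves two different variables.
Let the residues be taken at $\zeta$ for the letter $i$ and at $\omega$ for the letter $j$.
Apart from a factor which does not depend on the order of the product, its coefficient is as follows:
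$$
\begin{array}{c|ccc}
&(x_i^+,x_j^+)&(x_i^-,x_j^-)&(x_i^+,x_j^-)\\\hline
x_ix_j&\gamma^+_{ji}(\omega-\zeta)^{-1}&\gamma^-_{ji}(\omega-\zeta)&\gamma^-_{ji}(\omega-\zeta)^{-1}\\
x_jx_i&\gamma^+_{ij}(\zeta-\omega)^{-1}&\gamma^-_{ij}(\zeta-\omega)&\gamma^+_{ij}(\zeta-\omega)
\end{array}
$$
By (\ref{Eq:gamma}), these terms satisfy (R3) and cancel in (R4).

The remaining terms move the same variable twice. In $x_i^\pm(z)x_i^\pm(w)$, they are supported on $z=q^{\pm2}w$,
so they vanish when the denominator is cleared. This proves (R3). Since $\sh(2\hbar)=q-q^{-1}$, their contribution to $[x^+_{i,m},x^-_{i,l}]$ is
$$\frac1{q-q^{-1}}\sum_{|r|<\rho}\ \sum_{y\in\yy_{(i,r)}\cup\yy_{(i,r+1)}}\ \Res_{\zeta=y+2r\hbar}e^{(m+l)\zeta}\psi_i(e^\zeta).$$
For $r=\pm\rho$ we have $V_{v\pm\mathbf{e}_{i,r}}=0$. By (\ref{Eq:anti}), the corresponding inner sum acts as zero on $V_v$.
We may thus sum over all $|r|\le\rho$, and the residue theorem gives (R4).
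\end{proof}

\subsection{The commutant of the right action}

For a finite set $S\subset\cP_\beta$, put $V_S=\bigoplus_{v\in S}V_v$. Let $\cA_S$ be the finite-dimensional algebra of natural endomorphisms of this functor on $B_N\modfd$.
We write $1_v$ and $1_S$ for the projections. Let $\cY_S\subset\cA_S$ be the subalgebra generated by the $1_v$ and the
$1_{v'}g1_v$, where $v,v'\in S$ and $g\in\mathsf{G}$.

\begin{Prop}\label{Prop:dense}
For each finite set $S$ with $S_0\subset S\subset\cP_\beta$, there is a finite set $S^\sharp\supset S$, independent of $N$, $\rho$ and $\Lambda$,
such that $\cA_S=1_S\cY_{S^\sharp}1_S$ for all sufficiently large $\rho$.
\end{Prop}
\begin{proof}
Let $S'$ be the set of $v''\in\cP_\beta$ for which there are $v,v'\in S$ with $|v''_k-v_k|\le|v_k|+|v'_k|$ for all $k\in I\times\Z$.
Let $S^\sharp$ consist of $S'$ and its neighbors. Take $\rho$ so large that Proposition~\ref{Prop:rel} applies to $S^\sharp$.
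Put $\cY=\cY_{S^\sharp}$ and $\cA'=1_S\cY1_S$. By (R2) and (R4), the algebra $\cY$ contains
$1_{v'}x^\pm_{i,m}1_v$ and $\psi^\pm_{i,m}1_v$ for all $m$ and all $v,v'\in S'$.

\emph{Step 1. The algebra $\cA_S$ is spanned by products of the $L_k[p]$, the $R_k[p]$ and symmetric polynomials which pass only through elements of $S'$.}
By Proposition~\ref{Prop:full}, $1_{v'}\cA_S1_v$ is spanned by the images of the $\Theta(\dd,p)$. We argue by induction on $\dd$.
If $\overrightarrow{\dd}_{[i,r]}>v_{i,r}$ for some $r\ge0$, we apply Lemma~\ref{Lem:moves} with the $R$'s acting first.
If $\overleftarrow{\dd}_{[i,r]}>-v_{i,r}$ for some $r<0$, we apply it with the $L$'s acting first.
In both cases the products pass through an element outside $\cP_\beta$. So they vanish, and only lower terms remain.
Otherwise, the identity $\overleftarrow{\dd}_k-\overrightarrow{\dd}_k=v'_k-v_k$ shows that both numbers are at most $|v_k|+|v'_k|$.
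Then the non-zero products in Lemma~\ref{Lem:moves} stay in $S'$.

\emph{Step 2. We have $\cA_S=\cA'Z$, where $Z$ is generated by the symmetric polynomials in the alphabets of the new letters.}
Each new letter occurs once, so $Z$ is central. Let $p_d$ be the $d$-th power sum. For $k=[i,r]=(s,t)$, put
$$\textstyle p_d(k)=\sum_{s<\sigma<t}b_{ij_\sigma}p_d(\yy_\sigma)-p_d(\yy_s)-p_d(\yy_t).$$
For $m>0$, the coefficient of $z^{-m}$ in $\log(\psi_i^+(z)/\psi^+_{i,0})$ is
$$-\frac1m\sum_{r,d}q^{2rm}\frac{m^d}{d!}\,p_d([i,r]).$$
This sum is finite on $V_v$, and the functions $m\mapsto q^{2rm}m^d$ are linearly independent.
Hence $p_d(k)1_v\in\cY$ for $v\in S'$.

Let $s$ be a slot in the last block. Then $p_d(\yy_s)$ acts on $V_v$ through
$\End(E_{j_s}^{(c_s)}\eta_s)=\C$. For $d>0$ it is nilpotent, so it acts as zero. Now we solve for the $p_d(\yy_s)$ from right to left.
This shows that all symmetric polynomials act on $V_v$ through $\cY Z$. By (\ref{Eq:unit}), the same holds for the $L_k[p]$ and $R_k[p]$ between elements of $S'$.
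Step 1 now gives the claim.

\emph{Step 3. We have $\cA_{S_0}\subset\cA'$.}
For $v\in S_0$,
$$V_v(M)=\Hom\bigl(\eta_\ell,\ F_{j_\ell}^{(a_\ell)}\cdots F_{j_{\ell_0+1}}^{(a_{\ell_0+1})}X_{\ell_0}\bigr).$$
The functor $M\mapsto X_{\ell_0}$ is a closed embedding. So Steps 1 and 2 apply to the shorter word $(j_{\ell_0+1},\dots,j_\ell)$.
In Step 2 we then need only the new letters $j_s$ with $s>\ell_0$. Such a letter does not occur in the degree of $X_{\ell_0}$.
Thus $p_d(\yy_s)$ acts as a central element of the cyclotomic quotient which defines $\cL_{\lambda_\ell}$.
This quotient is a simple algebra, and the element is nilpotent for $d>0$. Hence it is zero.

\emph{Step 4.} Put $e=1_{S_0}$. By Proposition~\ref{Prop:dim}~(4), the exact functor $V_{S_0}$ kills no simple module.
So it is represented by a projective generator, and $\cA_Se\cA_S=\cA_S$.
We have $Z=\C+Z_+$ with $Z_+$ central and nilpotent. By Step 2, the ideal $\cA'e\cA'$ of $\cA'$ contains an element of $1+\cA_SZ_+$.
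This element is unipotent, so $1\in\cA'e\cA'$. Finally, Step 3 gives $\cA_S=\cA'(e\cA_Se)\cA'=\cA'$.
\end{proof}

\subsection{Passage to the limit}

\begin{Thm}\label{Thm:main}
There are bimodules $\hV^{\otimes\beta}$ with the properties (1)--(4) of Theorem~\ref{Thm:intro}.
Each $\hV^{\otimes\beta}$ is a direct sum of finitely generated projective right $\hH_Q(\beta)$-modules, and
\begin{equation}\label{Eq:qch}
\chi_q(\cF(M))=\sum_{v\in\cP_\beta}d_v(M)\,\mathbf{m}(\beta,v).
\end{equation}
\end{Thm}
\begin{proof}
In this proof, tensor products are taken over $\hH_Q(\beta)$. For $v\in\cP_\beta$, let $P_v$ be the finitely generated projective right module with
$\dim P_v\otimes L=d_v(L)$ for all simple modules $L$. Put $\hV^{\otimes\beta}=\bigoplus_vP_v$.
An exact functor from $B_N\modfd$ to vector spaces is determined up to isomorphism by its dimensions on the simple modules. Hence,
by Proposition~\ref{Prop:dim}~(2), we have $V_v\cong P_v\otimes-$ on $B_N\modfd$ in every approximation.

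We look for homomorphisms $x^\pm_{i,m}:P_v\to\bigoplus_rP_{v\mp\mathbf{e}_{i,r}}$ and $\psi^\pm_{i,m}:P_v\to P_v$.
The direct sum runs over the neighbors of $v$, so it is finite. We impose the following conditions after tensoring with $B_N$, for every $N$:
\begin{itemize}
\item[(a)] the relations (R1)--(R4) hold on each $P_v$;
\item[(b)] the only eigenvalue of $\psi^\pm_{i,m}$ on $P_v$ is the one prescribed by $\mathbf{m}(\beta,v)$;
\item[(c)] $\cA_S=1_S\cY_{S^\sharp}1_S$ for each finite $S\supset S_0$, where both sides are now formed with the functors $P_v\otimes-$.
\end{itemize}
Each $\Hom(P_v,P_{v'})$ is a countable inverse limit of finite-dimensional spaces. So we have countably many scalar unknowns and
countably many conditions. Each condition is constructible and involves finitely many unknowns. For (c), this holds because $\mathsf{G}$ and $S^\sharp$ are finite
and $\cY_{S^\sharp}$ is spanned by words of length at most $\dim\cA_{S^\sharp}$.

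By Propositions~\ref{Prop:rel} and \ref{Prop:dense}, any finite number of the conditions can be satisfied simultaneously.
Indeed, we use the largest $N$ which occurs, then choose $\rho$ large, and then choose $\Lambda$ large.
All the conditions are defined over a countable subfield $\Bbbk\subset\C$. By the compactness theorem, they have a common solution in a
countable extension field of $\Bbbk$. This field embeds in $\C$ over $\Bbbk$, so there is a solution over $\C$.

By (\ref{Eq:finite}), the operators on $\hV^{\otimes\beta}\otimes B_N$ are integrable. Lemma~\ref{Lem:Serre} gives (R5) for every $N$,
and hence on $\hV^{\otimes\beta}$. We have thus obtained a bimodule. The functor $\cF$ is exact, and by (b) the $\ell$-weight spaces of $\cF(M)$ are the $P_v\otimes M$.
This proves (\ref{Eq:qch}). Property (3) follows from Proposition~\ref{Prop:dim}~(3). The product in (3) makes sense, since each $q$-character is a monomial times a power series in the
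$A_{i,r}^{-1}$ $(r\ge0)$ and the $A_{i,r}$ $(r<0)$.

Homomorphisms and submodules respect $\ell$-weight spaces. In particular, there are no non-zero homomorphisms between the images for different $\beta$.
Let $M$ and $M'$ be $B_N$-modules, let $S\supset S_0$ be finite, and put $P_S=\bigoplus_{v\in S}P_v$.
Then $P_S\otimes B_N$ is a projective generator with endomorphism algebra $\cA_S$. So $P_S\otimes-$ is an equivalence $B_N\modfd\simeq\cA_S\modfd$.
By (c), a homomorphism $\cF(M)\to\cF(M')$ restricts to an $\cA_S$-linear map on $P_S\otimes M$. It therefore comes from a unique map $M\to M'$.
This map is determined by the restriction to $P_{S_0}\otimes M$, so it does not depend on $S$. Thus $\cF$ is fully faithful.
In the same way, a submodule of $\cF(M)$ meets $P_S\otimes M$ in $P_S\otimes M''$ for a unique submodule $M''\subset M$, which does not depend on $S$.
This proves (1) and (2).

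For (4), let $\beta=\alpha_i$ and $v=\mathbf{e}_{i,0}$. Then $a(v)$ is obtained from $a^\circ$ by subtracting $1$ in the slot $(i,1)$.
No slot strictly between $\ell_0$ and $(i,1)$ carries the letter $i$. Hence
$$E_{j_{\ell_0+1}}^{(a_{\ell_0+1})}\cdots E_{j_\ell}^{(a_\ell)}[\eta_\ell]=F_i[\eta_{\ell_0}],$$
and $d_v(L(i))=1$. The eigenvalue of $\psi^+_{i,0}$ on this $\ell$-weight space is $q^{-1}$, so $x^+_{i,0}$ does not kill it.
The only other element of $\cP_\beta$ supported in $\{i\}\times\Z$ is $0$. Therefore $d_0(L(i))\ne0$.

If $i$ is a source, then (\ref{Eq:P}) forces $v'\ge0$ for all $v'\in\cP_\beta$. So the simple module $\cF(L(i))$ has a highest vector of
$\ell$-weight $\mathbf{m}(\alpha_i,0)=Y_{i,0}$. If $i$ is a sink, then (\ref{Eq:P}) forces $v'\le\mathbf{e}_{i,0}$.
So there is a lowest vector of $\ell$-weight $\mathbf{m}(\alpha_i,\mathbf{e}_{i,0})=Y_{i,1}^{-1}$.
\end{proof}

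\begin{Cor}\label{Cor:basis}
The map $\ch_M\mapsto\chi_q(\cF(M))$ is an injective ring homomorphism on $\C[N]$. It sends the elements of the dual canonical basis to the $q$-characters of
pairwise non-isomorphic simple integrable modules. For $i_1,\dots,i_d\in I$, we have a finite decomposition
$$\chi_q(\cF(L(i_1)))\cdots\chi_q(\cF(L(i_d)))=\sum_{L\ \mathrm{simple}}[L(i_1)\circ\cdots\circ L(i_d):L]\ \chi_q(\cF(L)).$$
\end{Cor}
\begin{proof}
Injectivity follows from (\ref{Eq:qch}) and Proposition~\ref{Prop:dim}~(4). The other assertions follow from Theorem~\ref{Thm:main} and \cite{VV11, Rouquier12}.
\end{proof}

\begin{Rem}
Let $Q$ be a Dynkin quiver in which every vertex is a source or a sink. Then $\cF$ is an equivalence onto the category $\Cc_Q$ of \cite{HL15}, for a suitable height function.
Indeed, after the substitution of Remark~\ref{Rem:height}, the modules in Theorem~\ref{Thm:intro}~(4) are the fundamental modules which \cite{HL15} attaches to the simple roots.
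By Corollary~\ref{Cor:basis}, the functor $\cF$ maps $\hH_Q(\beta)\modfd$ into $\Cc_{Q,\beta}$. Composing with the inverse of the equivalence of \cite{Fujita18}, we get a closed embedding of
$B_N\modfd$ into itself. Its image is the module category of a quotient of the basic algebra of $B_N$. This quotient has the same dimension, so the embedding is an equivalence.
\end{Rem}

\begin{Rem}
Let $Q$ be an acyclic orientation of a cycle with $e\ge3$ vertices. The categories $\hH_Q(\beta)\modfd$ are then blocks of affine Hecke algebras of type $\mathsf{A}$ at a
primitive $e$-th root of unity \cite{BK09, Rouquier08}. Theorem~\ref{Thm:main} embeds these blocks into the integrable modules over a quantum toroidal algebra
whose parameter $q$ is not a root of unity.
\end{Rem}

\end{document}
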